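\documentclass[a4paper,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage[top=1.2in,bottom=1.4in,left=1.4in,right=1.4in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}

\title[Extreme points of rotation sets]{A note on extreme points of rotation sets for diffeomorphisms of the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct $C^\infty$ diffeomorphisms of the torus, isotopic to the identity, whose rotation sets have uncountably many extreme points.
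\end{abstract}

\maketitle

\section{Introduction}

\subsection{Shapes of rotation sets}
Let $f$ be a homeomorphism of $\T^2=\R^2/\Z^2$ isotopic to the identity, and let $\tilde f$ be a lift. The {\em rotation set} $\rho(\tilde f)$ consists of all limits of sequences
\[ \frac{\tilde f^{n_k}(z_k)-z_k}{n_k},\qquad z_k\in\R^2,\quad n_k\to+\infty. \]
Misiurewicz and Ziemian~\cite{MZ1} showed that it is compact and convex. A basic problem is to decide which convex sets occur, and in which regularity. This note is about the number of their extreme points.

Kwapisz~\cite{K1} realized every polygon with rational vertices by a $C^\infty$ diffeomorphism, and Passeggi~\cite{P} proved that such polygons, possibly degenerate, are the rotation sets of generic homeomorphisms. Le Calvez and Tal~\cite{LT} found an obstruction: the boundary of a rotation set contains no segment of irrational slope with a rational point in its interior.

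The first example with infinitely many extreme points is also due to Kwapisz~\cite{K2}. It is of class $C^1$, and he asked whether there is one of class $C^\infty$. Boyland, de Carvalho and Hall~\cite{BCH} later described a family of homeomorphisms with many non polygonal rotation sets. In all these examples the extreme points form a countable set with at most two accumulation points; see~\cite{PBC} for more recent work on non polygonal examples. Garc\'ia-Sassi and Tal~\cite[Section~1.2]{GT} record as an open question, even for homeomorphisms, whether a rotation set can have uncountably many extreme points.

\subsection{Cantor sets of extreme points}
We give a positive answer in the smooth category, which covers Kwapisz's question as well.

\begin{theorem}\label{thm:main}
There is a $C^\infty$ diffeomorphism of $\T^2$, isotopic to the identity, whose rotation set has a Cantor set among its extreme points. Moreover, the rotation sets of such diffeomorphisms are dense, for the Hausdorff topology, among the non empty compact convex subsets of the plane.
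\end{theorem}

We do not decide whether the rotation set of a diffeomorphism can be strictly convex. Our method also gives no analytic or area preserving diffeomorphisms.

\subsection{Slowing down and stopping}
The starting point is the proof, by Le Roux, Passeggi, Sambarino and Wolff~\cite{LPSW}, that time one maps of flows are weakly conjugate to the identity. They multiply a vector field by a {\em slowdown function} near a transverse curve and pass to a limit where the flow is stopped. They then use that a degenerate map can be approximated by very different dynamics.

Their transverse curves are met at most once by each orbit, so that slowing down is a conjugacy. Ours are met again and again. Slowing down then acts on a part of the rotation set as a projective contraction, and stopping crushes this part to a vertex. Read backwards, this says that a small perturbation of the stopped map can unfold a vertex into a prescribed shape.

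Three other ideas enter the proof. The action of projective maps on rotation sets was observed by Kwapisz; see~\cite{BCL}. Berger, Gourmelon and Helfter~\cite{BGH} discovered that a slow flow box can have any transit map while staying close to the identity. Lemma~\ref{lem:plug} below is a version of their theorem, and we prove it in the form we need. Finally, we use a composition of two long shears, like the maps $v^n\circ h^n$ of~\cite{LPSW}, to delay the orbits that we cannot follow.

\subsection{Dynamical consequences}
The phenomenon already occurs near the simplest maps.

\begin{corollary}\label{cor:id}
Every translation of $\T^2$, and in particular the identity, is a $C^\infty$ limit of diffeomorphisms whose rotation sets have uncountably many extreme points.
\end{corollary}

A vector $(a,b)$ is called totally irrational if $a,b,1$ are rationally independent.

\begin{corollary}
There is a $C^\infty$ diffeomorphism of $\T^2$ with a continuum of ergodic measures whose rotation vectors are distinct, totally irrational, and extreme in the rotation set.
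\end{corollary}

\begin{proof}
There are countably many rational lines, and each contains at most two extreme points. Every extreme point is the rotation vector of an ergodic measure, by~\cite[Theorem~2.4]{MZ1}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

\subsection{Some generalities regarding rotation sets}\label{ssec:gen}
We write points of $\R^3$ as $(z,t)=(x,y,t)$. A {\em field} is a smooth map $X\colon\T^3\to\R^2$, and fields carry the $C^\infty$ topology. The {\em trajectories} of $X$ are the integral curves of $(X,1)$ in $\R^3$. Following them from $t=0$ to $t=1$ gives a lift of a diffeomorphism of $\T^2$ isotopic to the identity. We denote its rotation set by $\rho(X)$.

If a forward trajectory stays at bounded distance from the ray $\R_+(z,1)$, then $z\in\rho(X)$. If the increase of a linear form $\theta$ along segments of trajectories is bounded above, then $\theta(z,1)\leqslant0$ for all $z\in\rho(X)$. In particular, $\rho(X)$ lies in the convex hull of the values of $X$.

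\begin{theorem}[Misiurewicz-Ziemian~\cite{MZ1,MZ2}]\label{thm:MZ}
The map $\tilde f\mapsto\rho(\tilde f)$ is continuous, for the uniform and Hausdorff topologies, at every $\tilde f$ whose rotation set has non empty interior.
\end{theorem}

Every invertible rational affine map has the form $z\mapsto B^{-1}(mz+k)$, where $B$ is an integer matrix, $m\geqslant1$ is an integer and $k\in\Z^2$. It sends $\rho(\tilde f)$ to the rotation set of $z\mapsto B^{-1}(\tilde f^m(Bz)+k)$. So we fix a convex rational polygon $\Pi$ with vertices $0,p_1,\ldots,p_d$, where $d\geqslant3$ and both coordinates of each $p_i$ are negative, and a number $\eta\in(0,1/4)$. It is enough to find a field whose rotation set is within $\eta$ of $\Pi$ and has a Cantor set of extreme points.

\subsection{Outline of the proof}
We first build a field $X_*$ with two {\em channels}, which are small flow boxes where the flow is stopped. Thin tubes lead from the exit of each channel back to its entrance. The only way across the circle $\{x=0\}$ in the positive direction is through the first channel, and the second one plays this role for $\{y=0\}$. Hence the origin is a vertex of the rotation set.

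Next we open each channel at a very low speed. We choose its transit map so that the orbits which keep returning to it imitate a given field $X$. The new field $\cR_N(X)$ has two projective copies of the relevant vertices of $X$. The imitation cannot be exact everywhere, because the tubes of the two channels have to pass through each other. We therefore arrange that an orbit is delayed, by more than it could ever gain, before the imitation fails for it.

Since $\cR_N(X_*)$ tends to $X_*$, the operation can be repeated with smaller and smaller perturbations. Each repetition splits every vertex under consideration into two.

\subsection{Slow flow boxes}
Fix $a\in(0,1)$. Consider the smooth diffeomorphisms of $(-1,1)\times\R$ that commute with $(\sigma,\tau)\mapsto(\sigma,\tau+1)$ and are supported in $[-a,a]\times\R$. Let $\mathcal D_a$ be the set of those isotopic to the identity among such maps. The next lemma is proved in Section~\ref{sec:plug}.

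\begin{lemma}\label{lem:plug}
Let $T\in\mathcal D_a$. For every large real $M$ there is a smooth vector field $Z_M(T)$, $1$-periodic in time and compactly supported in the rectangle $\{(\xi,\sigma)\in(0,1)\times(-1,1)\}$, with the following properties.
\begin{enumerate}
\item The field $M^{-1}\partial_\xi+Z_M(T)$ has $\dot\xi>0$. Its orbit leaving $(0,\sigma)$ at time $\tau$ reaches $(1,\sigma')$ at time $\tau'+M$, where $(\sigma',\tau')=T(\sigma,\tau)$.
\item $Z_M(T)$ tends to $0$ in the $C^\infty$ topology as $M\to\infty$.
\item For fixed $M$, the map $Z_M$ extends continuously to a neighborhood of $T$ in $\mathcal D_a$, and (1) remains true there.
\end{enumerate}
\end{lemma}

\subsection{The stopped field}\label{ssec:model}

\subsubsection*{Lines}
We will use a second basis of $\Z^3$,
\[ e_U=(1,0,0),\qquad e_V=(-1,0,1),\qquad e_\varphi=(-1,-1,0), \]
whose coordinates are $U=t+x-y$, $V=t$ and $\varphi=-y$. Let $\Gamma\subset\T^3$ be the union of the five closed geodesics through the origin directed by $e_\varphi$, $10e_\varphi\pm e_U$ and $10e_\varphi\pm e_V$, and of $d$ pairwise disjoint closed geodesics directed by the vectors $(p_i,1)$. Their projections to $\T^2$ have positive slopes. The first five projections miss the points $(0,1/7)$ and $(1/7,0)$, and we choose the others to miss them too.

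A vector $(\zeta,r)\in\R^2\times\R$ is {\em $x$-backward} if $\zeta_x\leqslant-\kappa|\zeta|$ and $r\geqslant-|\zeta|$, and we define {\em $y$-backward} likewise. The constant $\kappa\in(0,1/2]$ is chosen so that each $(p_i,1)$ is backward in both senses. The same then holds for $e_\varphi+se_U$ and $e_\varphi+se_V$ when $|s|\leqslant1/10$.

\subsubsection*{Channels and tracks}
We describe the objects of index $1$. Those of index $2$ are constructed in the same way, with $x$ and $y$ exchanged.

For small $\delta>0$, define a coordinate $\sigma$ by $y+2x=1/7+\delta\sigma/4$. The {\em channel} is the parallelogram $Q_1=\{|x|\leqslant\delta,\ |\sigma|\leqslant2\}$. Its entrance and exit are the sides $x=-\delta$ and $x=\delta$. We use the same words for its integer translates and their products with the time axis.

Choose a vector field $v_1$ on $\T^2$, with $x$-component $1$ and slope at most $-2$, such that:
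\begin{itemize}
\item its slope is $-2$ on the strip $\{|x|\leqslant\delta\}$;
\item its integral curve leaving $Q_1$ at $\sigma\in[1/4,3/4]$ enters $Q_1+(1,-2)$ at $\sigma-1$;
\item its integral curve leaving $Q_1$ at $\sigma\in[-3/4,-1/4]$ enters $Q_1+(1,-3)$ at $\sigma+1$.
\end{itemize}
Such a field exists. In the variable $s=y+2x$, the prescribed holonomy is $s\mapsto s-\delta/4$ on the first interval and $s\mapsto s+\delta/4-1$ on the second. It extends to a lift $g$ of a circle diffeomorphism with $g(s)<s$. We take as integral curves the graphs of $x\mapsto s+\lambda(x)(g(s)-s)$, where $\lambda$ is smooth and non decreasing, equals $0$ near $[0,\delta]$ and $1$ near $[1-\delta,1]$, and satisfies $|\lambda(x)-x|\leqslant2\delta$.

The {\em tracks} are the four integral arcs that leave $Q_1$ at $\sigma=\pm1/3,\pm2/3$ and end at the next entrance. They are disjoint in $\T^2$. We give the {\em window} $\Phi^+=[0,0.6]\subset\R/\Z$ to those leaving at $2/3$ and $-1/3$, and the window $\Phi^-=[0.5,1.1]$ to those leaving at $1/3$ and $-2/3$.

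As $\delta\to0$ the tracks approach the geodesics of slopes $-2$ and $-3$ through $(0,1/7)$, which miss $(1/7,0)$. So we may fix $\delta$ such that $Q_2$ misses the tracks of index $1$ and the strip $\{|x|\leqslant\delta\}$, and symmetrically. We also require that the channels have diameter less than $1/4$ and miss the projection of $\Gamma$.

\subsubsection*{Clocks}
A {\em crossing} is a point where a track meets a track of the other index or the projection of $\Gamma$. These intersections are transverse, so there are finitely many crossings, and none lies in a channel. For each crossing $z$, choose two disjoint open arcs $J_1(z),J_2(z)$ of the time circle over $z$, both disjoint from $\Gamma$.

Choose lifts $\psi_z\colon\R\to\R$ of increasing circle diffeomorphisms, depending smoothly on $z\in\T^2$ and equal to the identity near the channels. We require that, at each crossing $z$ on a track of index $1$ with window $\Phi$, the arc $\psi_z(J_1(z))$ contains $\Phi+[-0.1,0.1]$. For a large integer $\Lambda$, set
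\[ \Theta_1(z,t)=\psi_z(t)-\Lambda x,\qquad Y_1=-\frac{\partial_t\Theta_1}{d\Theta_1(v_1,0)}\,v_1. \]
The function $\Theta_1$ is defined on $\R^3$, and modulo $1$ on $\T^3$. The field $Y_1$ is a positive multiple of $v_1$, and $\Theta_1$ is constant along its trajectories. We take $\Lambda$ so large that $|Y_1|<\eta$ and
\begin{equation}\label{eq:back}
d\Theta_1(\zeta,r)\geqslant|\zeta|\quad\text{for every $x$-backward vector $(\zeta,r)$,}
\end{equation}
and likewise for the index $2$. By Dirichlet's theorem we may also assume that $\Lambda x$ and $\Lambda y$ are within $0.1$ of integers at every crossing.

\subsubsection*{The skeleton}
Let $I^-$ and $I^+$ be short closed intervals centered at $1/3$ and $2/3$. The four {\em tubes} of index $1$ are formed by the trajectories of $Y_1$ that leave $Q_1$ with
\begin{equation}\label{eq:tube}
\sigma\in I^\pm\cup(I^\pm-1)\quad\text{and}\quad\Theta_1\in\Phi^\pm \bmod 1
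\end{equation}
(with the same sign throughout), followed up to the next entrance. Let $\Sigma_1\subset\T^3$ be the union of these tubes and of the part $\{|\sigma|\leqslant1\}$ of $Q_1$. Over a crossing $z$, the tubes of index $i$ occupy only times in $J_i(z)$. Hence $\Sigma_1$, $\Sigma_2$ and $\Gamma$ are pairwise disjoint when $I^\pm$ are reduced to points, and by compactness also when $I^\pm$ are short enough. We fix such intervals, and call $\Sigma_1\cup\Sigma_2$ the {\em skeleton}.

Let $\chi_1\colon\T^3\to[0,1]$ be smooth and equal to $1$ on $\Sigma_1$. We take its support so close to $\Sigma_1$ that it misses $\Gamma$, $Q_2$ and the support of $\chi_2$, and meets the strip $\{|x|\leqslant\delta\}$ only in $\{|\sigma|<2\}$. Let $b\colon\R/\Z\to[0,1]$ be a smooth stopping function, equal to $0$ on $[-\delta/2,\delta/2]$ and to $1$ outside a compact subset of $(-\delta,\delta)$. The stopped field is
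\[ X_*=b(x)\chi_1Y_1+b(y)\chi_2Y_2. \]
Let $\cX$ be the set of fields $X$ with $|X|<\eta$ that agree with $X_*$ outside the channels, and satisfy $\dot x\geqslant0$ in $Q_1$ and $\dot y\geqslant0$ in $Q_2$. These fields vanish on the lateral sides of the channels. Their trajectories can therefore enter a channel only by its entrance and leave it only by its exit. A {\em passage} is a segment of trajectory in a channel, from the entrance to the exit.

\subsection{Pseudo-trajectories}
Let $\Omega$ be the complement of the channels and of the supports of $\chi_1$ and $\chi_2$. It is a neighborhood of $\Gamma$ on which every $X\in\cX$ vanishes. A {\em slide} is a $C^1$ path in the lift of $\Omega$ whose velocity is both $x$-backward and $y$-backward. A {\em pseudo-trajectory} of $X$ is a finite concatenation of slides and of forward segments of trajectories. We write $\Delta$ for the variation of a quantity along a path.

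\begin{lemma}\label{lem:outside}
There is a constant $C\geqslant1$ with the following property. Let $X\in\cX$, and consider a pseudo-trajectory of $X$ that avoids the interior of $Q_1$ and whose endpoints are not interior to $Q_2$. Then
\[ \Delta x\leqslant1,\qquad\Delta\Theta_1\geqslant0,\qquad|\Delta z|\leqslant C(1+\Delta\Theta_1). \]
The symmetric statement holds for the index $2$.
\end{lemma}

\begin{proof}
A passage through $Q_2$ has $\Delta y=2\delta$, $\Delta x\leqslant-3\delta$ and $\Delta t\geqslant0$. We replace it by a straight segment, which is $x$-backward. The path then consists of $x$-backward portions and of trajectories of $\chi_1Y_1$. The latter field vanishes in the strip $\{|x|\leqslant\delta\}$ outside $Q_1$. So $x$ never increases near an integer value, and $\Delta x\leqslant1$.

Along a trajectory of $\chi_1Y_1$, the derivative of $\Theta_1$ is $(1-\chi_1)\partial_t\Theta_1\geqslant0$. By~\eqref{eq:back}, the projections to the plane of the backward portions thus have total length at most $\Delta\Theta_1$. The total increase of $x$ on the other portions is then at most $1+\Delta\Theta_1$. Their projections are tangent to $v_1$, so $C=1+\max|v_1|$ works.
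\end{proof}

We say that $X\in\cX$ {\em carries} a ray of $\R^3$ if some forward trajectory contained in the skeleton stays at bounded distance from it. A linear form $\theta$ on $\R^3$ is a {\em bound} for $X$ if:
\begin{itemize}
\item its three coefficients are within $1/4$ of those of $x$, or of those of $y$;
\item $\Delta\theta\leqslant10$ along every pseudo-trajectory of $X$.
\end{itemize}
The field $X_*$ carries $\R_+(0,0,1)$, since it vanishes at the center of $Q_1$. The forms $x$ and $y$ are bounds for $X_*$, since they cannot increase near an integer value.

We now fix $P=16C+45$ and an even integer $n\geqslant10(P+10)$. For an integer $N\geqslant1$, define a linear isomorphism $A_1^N$ of $\R^3$ by
\[ e_U\mapsto(1,-2,\Lambda+N),\qquad e_V\mapsto(1,-3,\Lambda+N),\qquad e_\varphi\mapsto(0,0,1/n). \]
Let $A_2^N$ be $A_1^N$ followed by the exchange of $x$ and $y$. Here $N$ is an index and not a power. The next proposition is the main step of the proof.

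\begin{proposition}\label{prop:copy}
For every large integer $N$ there is a continuous map $\cR_N$, from an open neighborhood of $X_*$ in $\cX$ to $\cX$, such that the following hold for $i=1,2$.
\begin{enumerate}
\item $\cR_N(X_*)$ tends to $X_*$ as $N\to\infty$.
\item If $X$ carries a ray, then $\cR_N(X)$ carries its image under $A_i^N$.
\item If $\theta$ is a bound for $X$, then a positive multiple of $\theta\circ(A_i^N)^{-1}$ is a bound for $\cR_N(X)$.
\end{enumerate}
\end{proposition}

Its proof occupies the next two paragraphs.

\subsection{Copying a field into a channel}

\subsubsection*{The holonomy of a box}
Let $X\in\cX$. Since $|X|<1/4$, both $U$ and $V$ increase along trajectories. So the trajectories cross the box $\cB=\{0\leqslant U,V\leqslant1\}$ from its entrance, made of the faces $U=0$ and $V=0$, to its exit, made of the other two faces. We parametrize both by $(\sigma,\varphi)\in[-1,1]\times\R$, where now $\sigma=U-V$. Let $H_X$ be the resulting map of $[-1,1]\times\R$.

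The four edges of $\cB$ project into $\Gamma$. Near them the trajectories are thus lines on which $\sigma$ and $\varphi$ are constant. It follows that $H_X$ is a smooth diffeomorphism, equal to the identity on a fixed neighborhood of $\sigma=\pm1$. It commutes with $\varphi\mapsto\varphi+1$, changes $\varphi$ by less than $1$, and depends continuously on $X$. The maps $H_{sX}$, $s\in[0,1]$, join it to the identity.

An exit point with $\sigma>0$ is the entrance point $(\sigma-1,\varphi)$ of $\cB+e_U$. An exit point with $\sigma<0$ is the entrance point $(\sigma+1,\varphi)$ of $\cB+e_V$. This is the rule that we imposed on $v_1$.

\subsubsection*{Two shears}
On the exit of $\cB$, the lines $\sigma=k$ and $\sigma=k\pm(\varphi-l)/10$, with $k,l\in\Z$, project into $\Gamma$. Choose $\varepsilon\in(0,1/10)$ such that all exit points within $4\varepsilon$ of these lines, in the $\sigma$ direction, lie over $\Omega$.

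Let $\beta_1\colon\R\to[0,1]$ be smooth and $1$-periodic, equal to $1$ within $3\varepsilon$ of the integers and to $0$ beyond $4\varepsilon$. Set
\[ S_1(\sigma,\varphi)=(\sigma,\varphi+P\beta_1(\sigma)). \]
Next take the $n$-periodic function equal to $1-\varphi/10$ on $[0,10]$, to $0$ on $[10,n/2]$, to $(\varphi-n/2)/10$ on $[n/2,n/2+10]$ and to $1$ on $[n/2+10,n]$. Truncate it to $[2\varepsilon,1-2\varepsilon]$ and round its corners slightly. This gives a smooth function $\gamma$ with values in $[2\varepsilon,1-2\varepsilon]$ and $|\gamma'|\leqslant1/10$, such that
\[ \gamma=2\varepsilon\ \text{ on }[10,n/2],\qquad\gamma=1-2\varepsilon\ \text{ on }[n/2+10,n]. \]
Let $\beta_2\colon\R\to[0,1]$ be smooth, equal to $1$ on $[-\varepsilon/4,\varepsilon/4]$ and supported in $(-\varepsilon/2,\varepsilon/2)$. For $k\in\{-1,0\}$ and $|r|\leqslant\varepsilon/2$ set
\[ S_2(k+\gamma(\varphi)+r,\varphi)=(k+\gamma(\varphi')+r,\varphi'),\qquad\varphi'=\varphi+P\beta_2(r), \]
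and let $S_2$ be the identity elsewhere. Every exit point moved by $S_1$ or $S_2$ lies over $\Omega$, and is joined to its image by a slide.

Finally, choose a diffeomorphism $h(\sigma,\varphi)=(h_\varphi(\sigma),\varphi)$, where $h_\varphi$ is $n$-periodic in $\varphi$, commutes with $\sigma\mapsto\sigma+1$, is the identity near the integers, and satisfies
\[ h_\varphi([\varepsilon,\gamma(\varphi)-\varepsilon/4])\subset I^-,\qquad h_\varphi([\gamma(\varphi)+\varepsilon/4,1-\varepsilon])\subset I^+. \]
We set
\[ G_X=h\circ S_2\circ S_1\circ H_X\circ h^{-1}. \]
A point $q\in[-1,1]\times\R$ is {\em clean} if $S_2\circ S_1$ increases the coordinate $\varphi$ of $H_X(h^{-1}(q))$ by less than $P$.

\begin{lemma}\label{lem:clean}
If $q$ is not clean, then $G_X$ increases its coordinate $\varphi$ by at least $P-1$. If $q$ is clean and $G_X(q)=(\sigma,\varphi)$, then $\sigma\in I^\pm\cup(I^\pm-1)$ and $\varphi/n\in\Phi^\pm \bmod 1$, for one of the two signs.
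\end{lemma}

\begin{proof}
The first claim holds because $h$ preserves $\varphi$ and $H_X$ changes it by less than $1$. Let $q$ be clean, and write $S_1H_Xh^{-1}(q)=(k+s,\varphi_0)$ with $k\in\{-1,0\}$ and $s\in[0,1]$. Then $s\in(3\varepsilon,1-3\varepsilon)$, and $r=s-\gamma(\varphi_0)$ satisfies $|r|>\varepsilon/4$.

If $r>0$ then $\gamma(\varphi_0)\neq1-2\varepsilon$, so $\varphi_0\in[0,n/2+10]$ modulo $n$. If $r<0$ then $\gamma(\varphi_0)\neq2\varepsilon$, so $\varphi_0\in[n/2,n+10]$ modulo $n$. The map $S_2$ preserves $r$, keeps $s$ in $[\varepsilon,1-\varepsilon]$, and adds a number in $[0,P]$ to $\varphi_0$. As $P+10\leqslant n/10$, the conclusion holds with the sign of $r$.
\end{proof}

\subsubsection*{Opening the channel}
We give each point of the entrance of $Q_1+(k,l)$ the {\em reading} $(\sigma,\varphi)=(\sigma,n(\Theta_1-Nk))$, and each point of its exit the reading $(\sigma,n(\Theta_1-N(k+1)))$. Here $\sigma$ is the transverse coordinate of this translate of the channel.

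In $Q_1$, replace $X_*$ by
\[ \chi_1\Big(\frac{b(x)}{\Lambda}+(1-b(x))\frac{\delta}{M}\Big)v_1. \]
The duration of a passage with $|\sigma|\leqslant1$ is a continuous increasing function of $M$, which tends to infinity. For large $N$ we choose $M$ so that this duration is $2\delta\Lambda+N+P/n$. Then $M\to\infty$ as $N\to\infty$, and such a passage adds $(0,P)$ to the reading.

In the variables $(\sigma,\tau)=(\sigma,\varphi/n)$, the map $G_X-(0,P)$ is an element $T_X$ of $\mathcal D_a$, for some $a$ independent of $X$. On $\{|x|\leqslant\delta/2,\ |\sigma|\leqslant1\}$ our field is $M^{-1}\partial_\xi$, where $\xi=x/\delta+1/2$. There we add the field $Z_M(T_X)$, given for $X$ close to $X_*$ by Lemma~\ref{lem:plug} applied to $T_{X_*}$. Since $\Lambda$ and $N$ are integers, the time of arrival at $\xi=0$ differs, modulo $1$, from the value of $\varphi/n$ at the entrance by a constant. We shift $Z_M(T_X)$ in time by this constant.

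We do the same in $Q_2$, and call the result $\cR_N(X)$. For large $N$ and $X$ close to $X_*$, it belongs to $\cX$ and depends continuously on $X$. Point (1) of Proposition~\ref{prop:copy} follows from Lemma~\ref{lem:plug}~(2).

A passage of $\cR_N(X)$ through $Q_1$ with $|\sigma|\leqslant1$ transforms the reading by $G_X$. A passage with $|\sigma|>1$ increases $\varphi$ by at least $P$, because $\chi_1\leqslant1$. We call a passage clean if its entrance reading is a clean point of $[-1,1]\times\R$.

\subsection{Rays and bounds}
By symmetry, we may prove points (2) and (3) for $i=1$ only. We write $A=A_1^N$.

Let $m$ be an entrance point of $Q_1+k(1,-2)+l(1,-3)$, with reading $q\in[-1,1]\times\R$. Its {\em shadow} $\bar m$ is the entrance point of $\cB+ke_U+le_V$ with coordinates $h^{-1}(q)$. The time coordinate of $m$ is $\varphi/n+(\Lambda+N)(k+l)-\Lambda\delta$. Hence any two such points satisfy
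\begin{equation}\label{eq:shadow}
m'-m=A(\bar m'-\bar m-\iota)+(0,s,0),
\end{equation}
where $|s|\leqslant\delta/2$ and $\iota$ is a difference of two points of $[0,1]e_U\cup[0,1]e_V$.

Suppose that the passage starting at $m$ is clean. By Lemma~\ref{lem:clean} its exit point satisfies~\eqref{eq:tube}. No slide meets a tube, so a pseudo-trajectory must follow this tube up to the next entrance point $m'$. On the way, the reading keeps its coordinate $\varphi$, and $\sigma$ changes by $\mp1$. Since $h$ commutes with this translation, we obtain:
\begin{itemize}
\item[$(*)$] $\bar m'$ is reached from $\bar m$ by following $X$ across one box, and then applying $S_1$ and $S_2$. In particular, a pseudo-trajectory of $X$ joins $\bar m$ to $\bar m'$.
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{prop:copy}~(2)]
Take a forward trajectory of $X$ in the skeleton. It avoids $\Omega$, so $S_1$ and $S_2$ fix the points where it leaves the successive boxes. By $(*)$, these points are the shadows of the successive entrance points of a trajectory of $\cR_N(X)$ whose passages are all clean. This trajectory lies in $\Sigma_1$, and~\eqref{eq:shadow} shows that it stays at bounded distance from the image of the ray.
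\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:copy}~(3)]
Let $\theta$ be a bound for $X$. Then $c=-\theta(e_\varphi)$ lies in $[1/2,3/2]$, while $|\theta(e_U)|\leqslant5/4$ and $|\theta(e_V)|\leqslant3/2$. We have
\[ \theta^*:=\theta\circ A^{-1}=\ell(z)-cn\big(t-\Lambda x-Nx\big), \]
where $\ell$ is the linear form on $\R^2$ with $\ell(1,-2)=\theta(e_U)$ and $\ell(1,-3)=\theta(e_V)$. Its norm is less than $8$. Note also that $cn\geqslant8C$.

Consider a pseudo-trajectory of $\cR_N(X)$, and let $m_1,\ldots,m_r$ be the starting points of its complete passages through $Q_1$. If the passages starting at $m_j,\ldots,m_{k-1}$ are all clean, then $\theta(\bar m_k-\bar m_j)\leqslant10$ by $(*)$. So~\eqref{eq:shadow} gives
\[ \theta^*(m_k-m_j)\leqslant10+3+1=14. \]

Now let $j<r$, and suppose that the passage starting at $m_j$ is not clean. By Lemma~\ref{lem:clean} and the remark on passages with $|\sigma|>1$, it increases $\Theta_1$ by at least $N+(P-1)/n$. Let $D\geqslant0$ be the further increase of $\Theta_1$ up to $m_{j+1}$. By Lemma~\ref{lem:outside}, the integer $x(m_{j+1}-m_j)$ is at most $1$, and the displacement in the plane is at most $1+C(1+D)$. Since $\Theta_1=t-\Lambda x$ at both points,
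\begin{align*}
\theta^*(m_{j+1}-m_j)&\leqslant8+8C(1+D)-c(P-1)-cnD\\
&\leqslant8+8C-\tfrac12(P-1)=-14.
\end{align*}
Two maximal blocks of clean passages are separated by a passage that is not clean. Summing, we get $\theta^*(m_r-m_1)\leqslant14$.

It remains to normalize $\theta^*$ and to treat the two ends of the path. Set
\[ \theta'=\frac{\theta^*}{cnN}=x+\frac1N\Big(\frac{\ell(z)}{cn}-(t-\Lambda x)\Big). \]
The following hold for $N$ large, independently of $X$ and $\theta$. The coefficients of $\theta'$ are within $1/4$ of those of $x$, and $\theta'(m_r-m_1)\leqslant1$. On a piece of trajectory inside a channel we have $\Delta\theta'\leqslant1$, because the channel is small and the coefficient of $t$ is negative. On a piece as in Lemma~\ref{lem:outside},
\[ \Delta\theta'\leqslant1+\frac1N\Big((1+\Delta\Theta_1)-\Delta\Theta_1+2\max|\psi_z(t)-t|\Big)\leqslant2. \]
Apart from its portion between $m_1$ and $m_r$, if there is one, our path consists of at most three pieces inside a channel and two pieces as in Lemma~\ref{lem:outside}. Therefore $\Delta\theta'\leqslant8$, and $\theta'$ is a bound for $\cR_N(X)$.
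\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:main}}
We first realize the vertices $p_i$ by thin tubes, a device which is folklore. Take bump functions with values in $[0,1]$ and disjoint supports in $\Omega$, the $i$-th one equal to $1$ on the geodesic of $\Gamma$ directed by $(p_i,1)$. Multiply the $i$-th one by $p_i$, and let $X'$ be the sum.

Let $X\in\cX$. The trajectories of $X+X'$ are pseudo-trajectories of $X$, and those of $X$ in the skeleton are unchanged. The set $\rho(X+X')$ contains $p_1,\ldots,p_d$, so it has non empty interior. It lies in the closed $\eta$-neighborhood of $\Pi$, since the values of $X+X'$ do.

We will choose integers $N_1,N_2,\ldots$ inductively, and set
\[ X_k=\cR_{N_1}\circ\cdots\circ\cR_{N_k}(X_*). \]
Suppose that this composition is defined and continuous near $X_*$. By Proposition~\ref{prop:copy}~(1), the next composition has the same property for large $N_{k+1}$, and $X_{k+1}$ tends to $X_k$ as $N_{k+1}\to\infty$.

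For a word $w=i_1\cdots i_k$ in the letters $1,2$, let $A_w=A_{i_1}^{N_1}\cdots A_{i_k}^{N_k}$. By Proposition~\ref{prop:copy}~(2), the field $X_k$ carries the ray through $A_w(0,0,1)$. We write this ray as $\R_+(z_w,1)$, so that $z_w\in\rho(X_k+X')$ and $|z_w|\leqslant\eta$. By point (3), the forms $x\circ A_w^{-1}$ and $y\circ A_w^{-1}$ are non positive at $(z,1)$ for every $z\in\rho(X_k+X')$. They vanish together only at $z=z_w$. Thus $z_w$ is the only point of this rotation set at which their sum is maximal.

The vectors
\[ A_1^N(0,0,1)=(2,-5,2\Lambda+2N),\qquad A_2^N(0,0,1)=(-5,2,2\Lambda+2N) \]
are not proportional, and their directions tend to that of $(0,0,1)$. So $z_{w1}\neq z_{w2}$, and both points tend to $z_w$ as $N_{k+1}\to\infty$.

Assume that $N_1,\ldots,N_k$ are chosen and that the points $z_w$ with $|w|=k$ are distinct. Choose $0<\varepsilon_k\leqslant\varepsilon_{k-1}/2$ such that they are more than $10\varepsilon_k$ apart. If a linear function is maximal on a compact convex set at a single point, then on every nearby convex set it is maximal at a nearby extreme point. So Theorem~\ref{thm:MZ} gives a closed neighborhood $\cU_k$ of $X_k$, in the space of all fields, such that for $X\in\cU_k$ the set $\rho(X+X')$ has an extreme point within $\varepsilon_k$ of each $z_w$. We take $\cU_k\subset\cU_{k-1}$, of diameter at most $2^{-k}$ for a complete metric. Then we choose $N_{k+1}$ so that $X_{k+1}$ is interior to $\cU_k$ and $|z_{wi}-z_w|\leqslant\varepsilon_k$ for all $w$ and $i$. This completes the induction.

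The fields $X_k$ converge to a smooth field $X_\infty$ that lies in every $\cU_k$. For $\omega\in\{1,2\}^{\mathbb N}$, the points $z_w$ given by the prefixes of $\omega$ converge to a point $z_\omega$, and $|z_\omega-z_w|\leqslant2\varepsilon_{|w|}$. Hence $\omega\mapsto z_\omega$ is continuous and injective. Each $z_\omega$ is a limit of extreme points of $K=\rho(X_\infty+X')$. The extreme points of a compact convex subset of the plane form a closed set, so each $z_\omega$ is extreme in $K$.

Finally, $K$ lies in the closed $\eta$-neighborhood of $\Pi$, and it contains $p_1,\ldots,p_d$ as well as a point within $\eta$ of the origin. It is therefore within $\eta$ of $\Pi$. By Paragraph~\ref{ssec:gen}, this proves Theorem~\ref{thm:main}. \qed

\section{Transit maps of slow flow boxes}\label{sec:plug}

It remains to prove Lemma~\ref{lem:plug} and Corollary~\ref{cor:id}. As in~\cite{BGH}, the point is that a translation becomes exponentially small after conjugation by a dilation.

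\subsection{A factorization}
In this paragraph $j$ is a large integer. An estimate $O(\cdot)$ on maps or vector fields is meant in every $C^r$ norm, with constants that may depend on $r$ but not on $j$ or on the factor under consideration.

\begin{lemma}\label{lem:factor}
Let $T\in\mathcal D_a$ and $m\geqslant1$. Then $T$ is a product of $O(j^2)$ factors, supported in a fixed strip $[-a',a']\times\R$ with $a'<1$ and commuting with $\tau\mapsto\tau+1$, each of one of the following types:
\begin{enumerate}
\item[(a)] the time one map of a vector field independent of $\tau$, of size $O(j)$;
\item[(b)] a map of the form $\id+O(j^{-m})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $a<a_1<a'<1$ and put $J=(-a_1,a_1)$. The function
\[ u(\sigma)=\sinh\big(\sinh(\tan(\pi\sigma/2a_1))\big) \]
identifies $J$ with $\R$. The fields $Y=\partial_u$ and $u\partial_u$ are flat at the ends of $J$, so they extend by zero to smooth vector fields.

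Let $B=B(\sigma)\partial_\sigma$ be supported in a fixed compact subset of $J$, bounded in every $C^r$ norm, and small. Then $Y+B=\partial_{u_B}$ on $J$, for a coordinate $u_B$ such that $u_B-u$ is bounded in every $C^r$ norm and constant near each end of $J$. Thus $E=u_B\partial_{u_B}$ also extends smoothly, with $E=O(1)$. For every $1$-periodic function $g(\tau)$,
\begin{equation}\label{eq:dil}
\exp\big(g(Y+B)\big)=\exp(jE)\circ\exp\big(e^{-j}g(Y+B)\big)\circ\exp(-jE).
\end{equation}
If each $C^r$ norm of $g$ is at most polynomial in $j$, these three factors are of types (a), (b), (a).

Now let $F=\id+O(\alpha)$ commute with $\tau\mapsto\tau+1$ and be supported over a fixed compact subinterval of $J$, where $\alpha=j^{-e}$ and $e\geqslant1$ is fixed. We claim that $F$ is the product of $O(j)$ admissible factors and of a map $\id+O(\alpha^{3/2})$.

Let $S$ be a fixed map of type (a) with $S(\sigma,\tau)=(\sigma,\tau+\sigma)$ for $\sigma\in J$. Viewing $F-\id$ as a vector field, write it as $W+S_*W'$, where $W$ and $W'$ are multiples of $\partial_\sigma$ of size $O(\alpha)$. Expand $W=\sum_{k\geqslant1}g_k(\tau)B_k$ in a Fourier series, where the $g_k$ list the constant $1$ and the sines and cosines by increasing frequency. The fields $B_k$ are independent of $\tau$, and $B_k=O(\alpha k^{-s})$ for every $s$. Set
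\[ F_k=\exp\big(-\sqrt\alpha\,g_kY\big)\circ\exp\big(\sqrt\alpha\,g_k(Y+B_k/\sqrt\alpha)\big). \]
For $k\leqslant j$, this is a product of six admissible factors by~\eqref{eq:dil}. It is also the time one map of the time dependent vector field
\[ \exp\big(t\sqrt\alpha\,g_kY\big)^*(g_kB_k)=g_kB_k+O(\alpha^{3/2}k^{-2}),\qquad t\in[0,1]. \]
In this estimate, the rapid decay of $B_k$ absorbs the powers of $k$ produced by differentiating in $\tau$. The norms of these fields have sum $O(\alpha)$, and the tail $\sum_{k>j}g_kB_k$ is $O(\alpha^2)$. Therefore
\[ F_j\circ\cdots\circ F_1=\id+W+O(\alpha^{3/2}). \]
We treat $W'$ in the same way and conjugate by $S$. Composing the two products proves the claim.

The remainder is supported over an interval larger than the initial one by $O(\sqrt\alpha)$. So we may repeat the argument, and after a bounded number of steps the remainder is of type (b). To conclude, we cut a smooth isotopy from $\id$ to $T$ into $j$ equal parts. This writes $T$ as a product of $j$ maps $\id+O(1/j)$.
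\end{proof}

\subsection{Realization by slow fields}

\begin{proof}[Proof of Lemma~\ref{lem:plug}]
Fix $r\geqslant1$, and apply Lemma~\ref{lem:factor} with $j=\lfloor M^{1/(2r+4)}\rfloor$ and $m=(2r+4)(r+1)$. Join each factor to the identity, by its flow in case (a) and by linear interpolation in case (b). Run these isotopies one after the other, in equal subintervals of $\xi\in[0,1/2]$, with a fixed reparametrization that is constant near the endpoints.

We obtain an isotopy from $\id$ to $T$, parametrized by $\xi\in[0,1]$. It is generated by a field $W(\xi,\sigma,\tau)=(W^\sigma,W^\tau)$. In the $C^r$ norm with respect to all three variables, $W$ is the sum of a term $O(j^{2r+3})$ independent of $\tau$ and of a term $O(j^{2r+2-m})$. So the function $M^{-1}W(\xi,\sigma,t-M\xi)$ has $C^r$ norm
\[ O\big(M^{-1}j^{2r+3}+M^{r-1}j^{2r+2-m}\big), \]
which tends to $0$. Define $M^{-1}\partial_\xi+Z_M(T)$ by the equations
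\[ \dot\xi=\frac1{M+W^\tau},\qquad\dot\sigma=\frac{W^\sigma}{M+W^\tau}, \]
where $W$ is evaluated at $(\xi,\sigma,t-M\xi)$. Along a solution, the variable $\tau=t-M\xi$ satisfies $d\tau/d\xi=W^\tau$, and $d\sigma/d\xi=W^\sigma$. This gives (1). The field $Z_M(T)$ tends to $0$ in $C^r$, and (2) follows by letting $r$ grow slowly with $M$.

For $T'$ close to $T$, we add the linear interpolation from $\id$ to $T'\circ T^{-1}$ on the unused interval $\xi\in[1/2,1]$, reparametrized in the same way. This gives (3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:id}]
We follow the construction of~\cite{BGH}. Let $f$ be given by Theorem~\ref{thm:main}. By the fragmentation lemma, $f=T_k\circ\cdots\circ T_1$, where each $T_i$ is isotopic to the identity with compact support in an annulus $I_i\times\R/\Z$. These isotopies determine a lift $\tilde f$.

Take a large integer $M$ and the constant field $(kM)^{-1}\partial_x$. In each rectangle $(\frac{i-1}k,\frac ik)\times I_i$, add the field $Z_M(T_i)$, rescaled affinely. The resulting field $X$ tends to $0$ as $M\to\infty$. Its trajectory through $(0,y,t)$ reaches $(1,y',t'+kM)$, where $(y',t')=\tilde f(y,t)$. Hence $\rho(X)$ is the image of $\rho(\tilde f)$ under the projective map
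\[ (a,b)\mapsto\frac{(1,a)}{kM+b}, \]
and it has uncountably many extreme points.

This proves the corollary for the identity. If $\tilde g$ is such a map close to the identity, then $z\mapsto(\tilde g(qz)+p)/q$ is close to the translation by $p/q$, for fixed $p\in\Z^2$ and $q\geqslant1$. Its rotation set is an affine image of $\rho(\tilde g)$, and rational translations are dense among all translations.
\end{proof}

\end{document}
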